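\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{Conjecture}{Conjecture}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mG}{\mathbb{G}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\val}{val}
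\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\title{On a Waldspurger type formula for Ginzburg--Rallis periods and Whittaker periods: the case of $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wan and Zhang conjectured an Ichino--Ikeda type formula for a period of Ginzburg--Rallis type on the split group $E_7$.
Together with the Lapid--Mao conjecture, it predicts that the square of this period is the square of the Whittaker period times the central value of the $L$-function of degree $56$.
We prove such a formula for tempered cusp forms over $\mQ$ whose local components are principal series, in general position at infinity.
It holds up to a non-zero constant depending only on the components at a finite set of places, where the Euler factors are defined by Ginzburg's zeta integrals.
The proof rests on a new comparison of relative trace formulas, whose fundamental lemma we establish for the full spherical Hecke algebra at almost all places.
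\end{abstract}
\maketitle

\section{Introduction}
A formula of Ichino--Ikeda type \cite{II} expresses the square of an automorphic period, divided by the Petersson norm, as a central $L$-value divided by an adjoint $L$-value.
The basic example is the conjecture of Lapid and Mao \cite{LM1}, in which the period is the Whittaker coefficient and no central value occurs.
By automorphic descent it has been proved, in some cases under local hypotheses, for metaplectic groups \cite{LM2}, for unitary groups by Morimoto \cite{Mo1,Mo2}, and for symplectic and even orthogonal groups \cite{LMM}.

These proofs pass through a functorial lift to a general linear group.
For $E_7$ no such lift is available, and the adjoint $L$-value is not even known to exist.
However, the quotient of an Ichino--Ikeda type formula by the Lapid--Mao formula contains neither the adjoint $L$-value nor the conjectural component group, so it makes sense unconditionally.
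We study this quotient for $E_7$.

Let $\bar G$ be the split adjoint group of type $E_7$ over a number field $F$, and let $\rho$ be the $56$-dimensional representation of its dual group.
There is a parabolic subgroup $\bar MU$, with $\bar M$ of type $3A_1$, and a character $\psi_U$ of $U$ whose stabilizer in $\bar M$ is $\bar H=\mathrm{PGL}_2$ (see Section~\ref{s:not}).
For a cusp form $\varphi$ put
\[
\cP(\varphi)=\int_{[\bar H]}\int_{[U]}\varphi(uh)\psi_U(u)^{-1}\,du\,dh,
\qquad
\cW(\varphi)=\int_{[N]}\varphi(n)\psi_N(n)^{-1}\,dn .
\]
Here $\cW$ is the Whittaker period. The period $\cP$ was introduced by Wan and Zhang \cite{WZ} as an analogue of the period of Ginzburg and Rallis \cite{GR} on $\GL_6$.

Let $\pi$ be an irreducible cuspidal representation of $\bar G(\mA)$, unramified outside a finite set $S$.
Suppose that the two corresponding spaces of functionals on $\pi_S$ are lines, and fix generators $\cP_S$ and $\cW_S$.
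As multiplicity one is not available, we choose isometric embeddings $\iota_1,\dots,\iota_r$ of $\pi$ whose images are orthogonal and span the $\pi$-isotypic cusp forms.
On vectors which are spherical outside $S$ we have $\cP\circ\iota_k=c_k\cP_S$ and $\cW\circ\iota_k=w_k\cW_S$. Set
\[
\|\cP\|_\pi^2=\sum_k|c_k|^2,\qquad \|\cW\|_\pi^2=\sum_k|w_k|^2 .
\]

\begin{Conjecture}[{\cite[Section~1.3]{WZ}} together with \cite{LM1}]\label{conj}
Let $\pi$ be tempered, and normalize $\cP_S$ and $\cW_S$ by integrals of matrix coefficients. Then
$\|\cP\|_\pi^2=C_S\,L^S(\frac12,\pi,\rho)\,\|\cW\|_\pi^2$
with an explicit constant $C_S$ independent of $\pi$.
\end{Conjecture}

Wan and Zhang computed the unramified local factors of $\cP$. For $\GL_6$, one direction of the non-vanishing statement is in \cite{PWZ}. We know of no earlier formula for $\cP$ on $E_7$ over a number field.

Ginzburg \cite{Gi} represented $L^S(s,\pi,\rho)$ by a Rankin--Selberg integral.
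His local integrals define a factor $L_S(s,\pi_S)$, and we put $\Lambda(s,\pi)=L_S(s,\pi_S)L^S(s,\pi,\rho)$ (see Section~\ref{ss:gin}).
It is holomorphic at $s=\frac12$ if $\|\cW\|_\pi\neq0$. A product containing a vanishing $\|\cW\|_\pi$ is read as zero.
Throughout, $p_0$ is a sufficiently large absolute constant. Our main result is the following.

\begin{theorem}\label{main}
Let $F=\mQ$, and let $S$ contain $\infty$ and the primes up to $p_0$.
For each $v\in S$ let $\pi_v$ be an irreducible unitary principal series of $\bar G(\mQ_v)$.
Assume that the $56$ weights of $\rho$ take distinct values on the infinitesimal character of $\pi_\infty$.
Then there is a constant $\kappa(\pi_S)\ne0$ such that
\[
\|\cP\|_\pi^2=\kappa(\pi_S)\,\Lambda(\tfrac12,\pi)\,\|\cW\|_\pi^2
\]
for every cuspidal $\pi$ which has these components at $S$, is unramified outside $S$, and is tempered at some prime outside $S$.
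\end{theorem}

This applies to every tempered Hecke--Maass cusp form for $\bar G(\mathbb Z)$ whose spectral parameter satisfies the condition above.
It shows in particular that $\cP$ can be non-zero on such a $\pi$ only if $\pi$ is isomorphic to a globally generic representation.
Eliminating the local factors, we obtain an identity of the kind found by Waldspurger for forms of half-integral weight.

\begin{corollary}\label{cor}
If $\pi$ and $\pi'$ are as in Theorem~\ref{main}, with the same components at $S$, then
\[
\|\cP\|_\pi^2\cdot\|\cW\|_{\pi'}^2\,L^S(\tfrac12,\pi',\rho)=\|\cP\|_{\pi'}^2\cdot\|\cW\|_{\pi}^2\,L^S(\tfrac12,\pi,\rho).
\]
\end{corollary}

\begin{Remark}
Theorem~\ref{main} falls short of Conjecture~\ref{conj} in three ways.
The field and the components at $S$ are restricted.
The constant $\kappa(\pi_S)$ is not evaluated.
Finally, we do not prove that $L_S(s,\pi_S)$ has no pole at $s=\frac12$.
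It has none as soon as one globally generic $\pi$ with the given $\pi_S$ satisfies $L^S(\frac12,\pi,\rho)\ne0$, and then $\Lambda$ may be replaced by $L^S$ in the theorem.
\end{Remark}

We compare the relative trace formula for $(\cP,\cP)$ with the one for $(\cW,\cZ)$, where $\cZ$ is Ginzburg's integral at the center of symmetry.
On the Levi subgroup $\bar M$ this is the seesaw used by Harris--Kudla \cite{HK} and Ichino \cite{I2} for triple products, and the use of the Siegel--Weil formula for $\GL_6$ goes back to \cite{GR}.
On $E_7$ we have no seesaw, but both geometric sides turn out to be sums over the rational points of the Levi subgroup.
The local result which makes the comparison possible is the following (see Theorem~\ref{FL}).

\begin{theorem}
Over a non-archimedean local field of residual characteristic greater than $p_0$, the two families of orbital integrals coincide for every spherical Hecke function.
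\end{theorem}

From it we deduce an identity of global relative characters on the open cells, over any number field and with arbitrary ramification (Theorem~\ref{spec}).

Proofs of relative fundamental lemmas by Fourier transform, such as the recent one of Mao and Wan \cite{MaW}, use linear models which $E_7$ lacks.
Like Ng\^o \cite{Ng}, we instead let the orbital integrals move along a curve.
We show that both sides are traces of Verdier self-dual complexes, by a cleanness argument modelled on \cite{FGV,Ga}.
The Casselman--Shalika formula shows that their difference is small in mean square, and a self-dual class which is that small is zero.
This last step combines Katz's orthogonality relations \cite{Ka} with a use of duality and weights close to Sawin's \cite{Saw}.
Only groups of relative rank at most one require a computation.

The paper is arranged as follows.
Section~\ref{s:not} fixes notation.
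In Section~\ref{s:orb} we state the fundamental lemma and treat rank one.
Sections~\ref{s:mean} and \ref{s:dual} complete its proof.
In Section~\ref{s:decay} we make certain theta series rapidly decreasing by a Hecke operator.
Section~\ref{s:comp} compares the trace formulas, and Section~\ref{s:proof} proves Theorem~\ref{main}.

\section{Notation and Preliminaries}\label{s:not}
\subsection{Groups}
\begin{itemize}
\item $\alpha_1,\dots,\alpha_7$ are the simple roots of $E_7$ in Bourbaki's order.
$G$ is the split reductive group whose character lattice is freely generated by them and by a character $\varepsilon_1$ with $\langle\varepsilon_1,\alpha_i^\vee\rangle=\delta_{i7}$.
Its derived group is simply connected and its center is $Z\simeq\mG_m$. A bar denotes the image in $\bar G=G/Z$.
\item $B=TN$ is the Borel subgroup, $\nu$ generates $X^*(G)$, and $\omega_i\in X^*(T)$ are lifts of the fundamental weights. A superscript $-$ denotes the opposite subgroup.
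\item $LV$ is the standard parabolic subgroup obtained by removing $\alpha_1,\alpha_3$.
We have $L=\GL_6\times\mG_m^2=\{(g,\mathsf a,\mathsf b)\}$, where $\alpha_7,\alpha_6,\alpha_5,\alpha_4,\alpha_2$ are the simple roots $\varepsilon_i-\varepsilon_{i+1}$ of $\GL_6$ in this order, $\alpha_3=\varepsilon_5+\varepsilon_6-\mathsf a$ and $\alpha_1=\mathsf b$.
Thus $V/[V,V]=(\wedge^2\otimes\mathsf a^{-1})\oplus\mathsf b$.
\item $P=MU$ is obtained by removing $\alpha_j$, $j\in\mathcal I=\{1,3,4,6\}$.
Thus $M=\GL_2^3\times\mG_m^2=\{(m_1,m_2,m_3,\mathsf a,\mathsf b)\}$.
We put $\det m=\prod\det m_i$ and $N_M=N\cap M$, and let $A$ be the center of $M$.
\item $H=\{(h,h,h,\det h,1)\}\simeq\GL_2$.
\item $\GSp_6=\{(g,\mathrm{sim}(g),1)\}\subset L$ is defined by $\mathsf J=e_1\wedge e_2+e_3\wedge e_4+e_5\wedge e_6$, and $Q$ is a Siegel parabolic subgroup of it.
\item $t(m)\in T$ is obtained from $m\in M$ by replacing each $m_i$ by $\mathrm{diag}(\det m_i,1)$. These elements form a torus $T_1$, and $M=T_1\ltimes\SL_2^3$.
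\item The two sides of the comparison are labelled $\bullet\in\{\I,\II\}$. We put
\[
(N_\I,R_\I,W_\I)=(U,\,U^-,\,0),\qquad (N_\II,R_\II,W_\II)=(N,\,\Sp_6V^-,\,\Mat_{2\times6}).
\]
$R_\II$ acts on $W_\II$ on the right through $\Sp_6$.
\end{itemize}

\subsection{Characters}\label{ss:char}
Let $\psi$ be a non-trivial additive character. Each character below is $\psi\circ\ell$ for a linear form $\ell$ on the abelianization.
\begin{itemize}
\item For $\psi_N$, $\ell$ is the sum of the simple root coordinates.
\item For $\psi_U$, $\ell=\tr Y_1+\tr Y_2+u_{\alpha_3}+u_{\alpha_1}$, where $Y_1,Y_2$ are the $2\times2$ blocks just above the diagonal of $\GL_6$. We define $\psi_{U^-}$ in the same way.
\item For $\psi_{V^-}$, $\ell=\langle\mathsf J,\cdot\rangle+u_{-\alpha_1}$. We extend it trivially to $R_\II$.
\end{itemize}
The coordinates are chosen so that $\psi_{U^-}=\psi_{V^-}$ on the root groups of $-\alpha_1$ and $-\alpha_3$.
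The group $H$ fixes $\psi_{U}$ and $\psi_{U^-}$, and $\GSp_6$ fixes $\psi_{V^-}$.
We omit the subscript when the group is clear.

In all four cases each irreducible summand of the space of linear forms carries a relative invariant of the Levi subgroup, namely a coordinate, a determinant or a Pfaffian. These invariants equal $\pm1$ at $\ell$.
Over a complete discrete valuation ring, the integral points of the Levi subgroup act transitively on the integral forms at which they are units.

\subsection{Other notation and measures}
\begin{itemize}
\item Over a non-archimedean field we use the usual symbols $\mO,\varpi,q$ and $K=G(\mO)$.
In Sections~\ref{s:orb}--\ref{s:dual} the residual characteristic exceeds $p_0$, the conductor of $\psi$ is $\mO$, and the $\mO$-points of each group have volume one.
\item For a dominant coweight $\mu$, $h_\mu\ge0$ is the spherical function whose Satake transform is the irreducible character $\chi_\mu$.
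\item A \emph{shell} is a subset of $M(F)$ on which $\nu$ and the $\omega_j$, $j\in\mathcal I$, have prescribed valuations.
\item Over a number field, $[X]=X(F)\backslash X(\mA)$. Haar measures are fixed once and for all.
\end{itemize}

\subsection{Weil representation}\label{ss:weil}
Write $y\in W_\II$ by columns as $(y_1^+,y_1^-,\dots,y_3^+,y_3^-)$.
The Weil representation $\omega$ of $\Sp_6$ attached to the quadratic space $(\Mat_2,\det)$ acts on Schwartz functions $\tilde\Phi$ on $W_\II$ by right translation.
We pass to functions on $\Mat_2^3$ by
\begin{equation}\label{pft}
\Phi\bigl((y_i^+,\xi_i)_i\bigr)=\int\tilde\Phi(y)\,\psi\Bigl(\sum_i\det(\xi_i,y_i^-)\Bigr)\,dy^- .
\end{equation}
In the $i$-th copy of $\SL_2$, the element $\left(\begin{smallmatrix}1&\beta\\&1\end{smallmatrix}\right)$ then acts by $\psi(\beta\det x_i)$, and $\mathrm{diag}(c,c^{-1})$ acts by $|c|^2$ times the substitution $x_i\mapsto cx_i$.
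Let $\Phi_0$ be the characteristic function of $\Mat_2(\mO)^3$.

For $\Xi$ in the compact induction $\mathrm{ind}_{\SL_2^3}^M\omega$, put
\begin{equation}\label{levi}
\Omega_\Xi(m)=|\det m|\;\Xi(t(m))(m_1,m_2,m_3).
\end{equation}
The map $\Xi\mapsto\Omega_\Xi$ commutes with translation by $A$.
It also commutes with $\mathfrak z$, which denotes the Bernstein center of $M$ or, over $\mathbb R$, the center of its enveloping algebra.
Indeed, this map realizes the Whittaker coinvariants of the Shimizu correspondence $\sigma\mapsto\sigma\boxtimes\sigma^\vee$ \cite{Sh}, which preserves cuspidal supports and infinitesimal characters.

\subsection{Open cells}
For $j\in\mathcal I$ let $v_j$ be a highest weight vector of weight $\omega_j$.
On its module there is an $R_\bullet$-invariant linear form with value $1$ at $v_j$.
For $\bullet=\I$ it is the coefficient $v_j^*$ of $v_j$.
For $\bullet=\II$ it exists because the $V^-$-coinvariants are trivial, $\wedge^2$ or $\wedge^4$ as a representation of $\SL_6$.
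Let $p_j(g)=p_j^\bullet(g)$ be its value at $g^{-1}v_j$. Then
\[
p_j(umr)=\omega_j(m)^{-1}\qquad(u\in U,\ m\in M,\ r\in R_\bullet).
\]
The $p_j$ are irreducible and pairwise coprime, since they are $B$-eigenfunctions attached to distinct fundamental weights.

\begin{lemma}\label{cell}
Let $P'=M'U'$ be obtained by removing $\alpha_j$, $j\in\mathcal I'\subset\mathcal I$.
Then $P'R_\bullet$ is the locus where $\prod_{j\in\mathcal I'}p_j\ne0$, and $P'\cap R_\bullet=M'\cap R_\bullet$ is connected.
In particular the open cells $G_\bullet^\circ=PR_\bullet$ are isomorphic to $U\times M\times U^-$ and $U\times T_1\times\Sp_6\times V^-$.
\end{lemma}
\begin{proof}
Side $\I$ is standard. On side $\II$, suppose that the product does not vanish at $g$.
Then $g^{-1}(\otimes_{j\in\mathcal I'}v_j)$ has a non-zero image in the $V^-$-coinvariants, so $g\in P'lV^-$ with $l\in L$.
The conditions on $p_4(l)$ and $p_6(l)$ say that $l^{-1}$ carries the flag of $P'\cap L$ to a flag of non-degenerate subspaces.
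By Witt's theorem $l\in(P'\cap L)\Sp_6$.
The assertion on the stabilizer holds because $\Sp_6$ preserves orthogonal complements.
\end{proof}

\section{Orbital integrals}\label{s:orb}
\subsection{Statement of the fundamental lemma}
Let $F$ be a local field and $f\in C_c^\infty(G(F))$. For $m\in M(F)$ define
\begin{align*}
O_f(m)&=\int_U\int_{U^-}f(um\bar u)\,\psi_U(u)\psi_{U^-}(\bar u)\,d\bar u\,du,\\
\Omega_{f,\Phi}(m)&=|\det m|\int_U\int_{\Sp_6}\int_{V^-}f(u\,t(m)\,s\bar v)\,\psi_N(u)\psi_{V^-}(\bar v)\,(\omega(s)\Phi)(m_1,m_2,m_3)\,d\bar v\,ds\,du .
\end{align*}
The integrands are compactly supported, because the orbits involved are closed by Lemma~\ref{cell}. We write $\Omega_h=\Omega_{h,\Phi_0}$.

\begin{theorem}\label{FL}
Let $F$ be non-archimedean of residual characteristic greater than $p_0$. Then $O_h=\Omega_h$ on $M(F)$ for every spherical function $h$.
\end{theorem}

\subsection{Relative rank at most one}
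\begin{lemma}\label{rank1}
\begin{enumerate}
\item $O_{h_\mu}=\Omega_{h_\mu}$ on the shell of $\varpi^\mu$.
\item $O_{1_K}=\Omega_{1_K}$ on the shell of $\alpha_j^\vee(\varpi)^{-1}$, for each $j\in\mathcal I$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first descend to a Levi subgroup. Let $P'$ be as in Lemma~\ref{cell}, and assume $\val\omega_j(m)=\langle\omega_j,\mu\rangle$ for $j\in\mathcal I'$.
Let $g=umr$ or $g=u\,t(m)\,r$, with $r\in R_\bullet$, lie in the support of $h_\mu$.
On the module of highest weight $\omega_j$, the operator $g^{-1}$ has norm at most $q^{\langle\omega_j,\mu\rangle}=|p_j(g)|$.
Writing $g\in P'(F)k$ with $k\in K$, we see that the $p_j(k)$, $j\in\mathcal I'$, are units.
By Lemma~\ref{cell} and Lang's theorem, $k\in P'(\mO)R_\bullet(\mO)$.
Hence $r\in(R_\bullet\cap M')(F)R_\bullet(\mO)$, and we may take $g=u'm'$ with $u'\in U'$ and $m'\in M'$.
Now $v_j^*g^{-1}=\omega_j(m')^{-1}v_j^*u'^{-1}$, so the same bound shows that all $v_j^*u'^{-1}$ are integral. Thus $u'\in U'(\mO)$.
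Therefore both integrals are equal to the corresponding integrals on $M'$ for $h_\mu|_{M'}$.

(1) Take $P'=P$. We must show that, for spherical $h$ on $\GL_2$,
\[
|\det m|\int_{\SL_2}h(\mathrm{diag}(\det m,1)s)\,\omega(s)\Phi_0(m)\,ds=h(m).
\]
Up to central translation, we may take for $h$ the characteristic function of the integral matrices with $\val\det=n$.
The cosets which occur are represented by $\left(\begin{smallmatrix}\varpi^{-i}\det m&\beta\\&\varpi^i\end{smallmatrix}\right)$, with $0\le i\le n$ and $\beta\in\mO/\varpi^{n-i}$.
Such a coset contributes $q^{2i}\psi(\beta\varpi^{-i})\Phi_0(\varpi^{-i}m)$.
This vanishes unless $n\ge2i$, and then the sum over $\beta$ vanishes unless $i=0$. The identity follows.

(2) Take $\mathcal I'=\mathcal I\setminus\{j\}$.
If $j=1$ or $3$, the root groups of $\pm\alpha_j$ commute with $\SL_2^3$ and carry the same characters on both sides.
By (1) and the $A$-equivariance of \eqref{levi}, each side is $1_{M(\mO)}(\alpha_j^\vee(\varpi)m)$ times the same classical Kloosterman sum.

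Let $j=6$; the case $j=4$ is identical. We are reduced to $\GL_4$, with $t_i=\det m_i$, $\val t_1=-1$ and $\val t_2=1$.
We claim that both sides vanish unless $m_1/t_1$ and $m_2$ are integral.
In that case their reductions have rank one, and we claim that both sides are
\begin{equation}\label{kl}
\sum_{c\in(\mO/\varpi)^\times}\psi\Bigl(\frac{c}{t_2}-\frac{t_2\tr(m_1m_2^{-1})}{c}\Bigr)+q\,\epsilon ,
\end{equation}
where $\epsilon=1$ if the two reductions are proportional and $\epsilon=0$ otherwise.

On side $\I$, $m_2$ must be integral, and
\[
O(m)=q^4\int_{\Mat_2(\mO)^2}1_{\Mat_2(\mO)}(m_1+\mathsf Bm_2^{-1}\mathsf C)\,\psi(\tr\mathsf Bm_2^{-1}+\tr m_2^{-1}\mathsf C)\,d\mathsf B\,d\mathsf C .
\]
So $\varpi m_1$ must be integral. Write $\varpi m_1\equiv a_1{}^tb_1$ and $\varpi m_2^{-1}\equiv a_2{}^tb_2$ modulo $\varpi$, with column vectors $a_i,b_i$.
The support is given by $\mathsf Ba_2\equiv-ca_1$ and ${}^tb_2\mathsf C\equiv c^{-1}\,{}^tb_1$ for a unit $c$. Hence
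\[
O(m)=\sum_c\psi\bigl((-c\,{}^tb_2a_1+c^{-1}\,{}^tb_1a_2)/\varpi\bigr).
\]
The product of the two scalars is $\varpi^2\tr(m_1m_2^{-1})$ modulo $\varpi$, and both vanish exactly when $\epsilon=1$. This gives \eqref{kl}.

On side $\II$, let $\mathsf B/t_2$ be the upper right block of $u$, and put $t=t(m)$.
Then $ut\in K\Sp_4$ if and only if $\mathsf B$ is integral and $\det\mathsf B\equiv-t_1t_2\bmod\varpi$.
Each class of $\mathsf B$ modulo $\varpi$ contributes $\psi(\mathsf B_{21}/t_2)$ times the transform \eqref{pft} of $\tilde\Phi_0(yt^{-1}u^{-1})$.
Write $m_1=t_1(a,b)$ and $m_2=(a',b')$ by columns. This transform vanishes unless $a,a',b'$ are integral, and is then
\[
\int\psi\bigl(t_1\det(b,y)+\det(b',\mathsf B_{12}a+\mathsf B_{22}y)/t_2\bigr)\,dy,
\]
taken over $y\in\mO^2$ with $\mathsf B_{11}a+\mathsf B_{21}y\equiv a'\bmod\varpi$. It vanishes unless $b$ is integral.
Note that $\det(a,b)\equiv\det(a',b')\equiv0$.
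If $c=\mathsf B_{21}$ is a unit, the integral is
\[
q^{-2}\psi\bigl(t_1(\det(b,a')+\det(b',a))/c\bigr)=q^{-2}\psi\bigl(-t_2\tr(m_1m_2^{-1})/c\bigr),
\]
and there are $q^2$ choices of $(\mathsf B_{11},\mathsf B_{22})$.
If $\mathsf B_{21}\equiv0$, the integral is $1$ when $(a',b')\equiv\mathsf B_{11}(a,b)$ and $0$ otherwise, and there are $q$ choices of $\mathsf B_{12}$.
This gives \eqref{kl} again.
\end{proof}

\subsection{A common base}\label{ss:base}
For $(g,y)\in G\times W_\bullet$ in a free orbit put
\[
O_h^\bullet(g,y)=\int_{N_\bullet}\int_{R_\bullet}h(ngr)\,1_{W_\bullet(\mO)}(yr)\,\psi(n)\psi(r)\,dr\,dn .
\]
Let $Y=T_1\times\mG_m^3\times\mA^3\times\mA^3$, with coordinates $(t,e,e',w)$, and let $t_i$ be the determinant of the $i$-th block of $t$.
We embed $Y$ in $G\times W_\bullet$ as follows.
On side $\I$ we take the element $m$ with $t(m)=t$ and $m_i=\left(\begin{smallmatrix}e_i&w_i\\e_i'&*\end{smallmatrix}\right)$.
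On side $\II$ we take $(t,y)$ with $y_i^+={}^t(e_i,e_i')$ and $y_i^-={}^t(0,w_i)$.
By Lemma~\ref{cell}, $N_\bullet\times Y\times R_\bullet\to G\times W_\bullet$ is an open immersion.

Let $x_1,\dots,x_8$ be the functions $\nu$, $p_j$ $(j\in\mathcal I)$ and $e_i\prod_jp_j^{C}$, for a large integer $C$.
They form a basis of the characters of $T_1\times\mG_m^3$.
On both sides they extend to invariant regular functions on $G\times W_\bullet$, and the open set above is $\{x_1\cdots x_8\ne0\}$.

The quotient of the invariant volume forms is $J_\bullet\,dx\,de'\,dw$, where $J_\bullet$ is a monomial in $x$.
Relative to $d^\times t\,de\,de'\,dw$ the two densities are
\[
\delta_P(t)^{-1}\prod_i|e_it_i|^{-1}\quad(\bullet=\I),\qquad \delta_P(t)^{-1}\prod_i|e_i/t_i|\quad(\bullet=\II).
\]
Put $O_h^{\bullet,\natural}=|J_\bullet|^{1/2}O_h^\bullet|_Y$ and $\Omega_h^\natural=|J_\I|^{1/2}\Omega_h|_Y$.
In \eqref{pft} write $y_i^-=\beta_iy_i^++{}^t(0,w_i')$, so that $dy_i^-=|e_i|\,d\beta_i\,dw_i'$.
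Up to the factor $|t_1t_2t_3|$, the integral over the $\beta_i$ is the integral over $N_M$ in $O^\II_h$. We obtain
\begin{equation}\label{ft}
\Omega_h^\natural(t,e,e',w)=\int_{F^3}O_h^{\II,\natural}(t,e,e',w')\,\psi(w\cdot w')\,dw' .
\end{equation}

\section{A mean square estimate}\label{s:mean}
In this section implied constants may depend on $\mu$, but not on $q$ or $\psi$.

\begin{proposition}\label{mean}
Let $\Sigma$ be a shell. Then
\[
\int_\Sigma|O_{h_\mu}^{\I,\natural}-\Omega_{h_\mu}^\natural|^2\,dx\,de'\,dw\ll q^{-1},
\]
and the integral is $O(q^{-2})$ if $\mu=0$.
\end{proposition}

For a bi-$K$-invariant function $\phi$, let $\|\phi\|$ be its operator norm on $L^2(G)$. This is the supremum of its Satake transform $\hat\phi$ on the compact dual torus.
On non-negative functions the norm is monotone. So the estimates below extend by truncation to functions without compact support.
Let $N^i\subset N(F)$ be the subgroup where all simple root coordinates lie in $\varpi^{-i}\mO$.

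\begin{lemma}\label{kappa}
Fix $C>0$. Let $\vartheta$ be the measure on $N^1$ with density $1$ on $N^0$ and $Cq^{-1}$ on $N^1\setminus N^0$.
Then $1_K*\vartheta*1_K=1_K+\phi_0$, where $\phi_0\ge0$ vanishes on $K$ and $\|\phi_0\|\ll q^{-1}$.
\end{lemma}
\begin{proof}
The conductor of a non-degenerate character $\psi'$ of $N(F)$ trivial on $N(\mO)$ is a dominant coweight $\lambda$ of $\bar G$.
The Casselman--Shalika formula \cite{CS} gives
\[
\int_N\phi\,\psi'=\int\hat\phi\,|\chi_\lambda|^2\,d\mu_{\rm ST}.
\]
The Sato--Tate measure $\mu_{\rm ST}$ has density $1+O(q^{-1})$ with respect to the Plancherel measure.
Among the characters trivial on $N(\mO)$, those of conductor $\lambda$ have probability $(1-q^{-1})^7q^{-\sum_i\langle\alpha_i,\lambda\rangle}$, and the average of all of them is $1_{N^0}$.
Since $\chi_\lambda(1)$ is polynomial in $\lambda$, the measure $1_{N^0}dn$ has transform $1+O(q^{-1})$.
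Averaging over the characters trivial on $N^1$ shows in the same way that $1_{N^1}dn$ has transform $O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mean}]
Put $h=h_\mu$. By \eqref{ft} and the Plancherel theorem, $\Omega_h^\natural$ and $O_h^{\II,\natural}$ have the same norm on $\Sigma$.
Let $G_\Sigma\subset G(F)$ be the set where $\nu$ and the $p_j^\bullet$ have the valuations prescribed by $\Sigma$.
Up to a factor $1+O(q^{-1})$, the integral of $|O_h^{\bullet,\natural}|^2$ over $\Sigma$ is
\begin{equation}\label{sq}
\int_{G_\Sigma}h(g)\int_{N_\bullet}\int_{R_\bullet}h(ngr)\,\psi(n)\psi(r)\,\mathsf m(r)\,dr\,dn\,dg .
\end{equation}
Here $\mathsf m=1$ on side $\I$, and $\mathsf m(s\bar v)=\langle\omega(s)\Phi_0,\Phi_0\rangle$ on side $\II$.

Both $h$ and $G_\Sigma$ are invariant under $M(\mO)$ on the left.
On the right they are invariant under $M(\mO)$ on side $\I$, and under the center of $L(\mO)$ on side $\II$.
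So we may average $\psi(n)$ over its conjugates under $M(\mO)$ (side $\I$) or $T(\mO)$ (side $\II$), and $\psi(r)$ over the group acting on the right.
By Section~\ref{ss:char}, the conjugates of $\psi(n)$ are all the integral forms outside a hypersurface modulo $\varpi$.
Their average is $1$ if $n$ is integral in the abelianization, is $O(q^{-1})$ if it has a simple pole there, and is $0$ otherwise.
Hence the $n$-integral is dominated by the integral against $\vartheta$.

Let $\mathsf w(r)$ be the absolute value of the averaged $\psi(r)\mathsf m(r)$. We claim that
\begin{equation}\label{right}
\mathcal A(\phi):=\int_{R_\bullet}\phi(r)\,\mathsf w(r)\,dr\le\phi(1)+O(q^{-1})\|\phi\|\qquad(\phi\ge0).
\end{equation}
On side $\I$, $\mathsf w=O(q^{-1})$ unless $r$ is integral in the abelianization.
The set of such $r$ contributes at most $\phi(1)+O(q^{-1})\|\phi\|$, by Lemma~\ref{kappa} for the opposite group.
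The rest is $O(q^{-1})$ times a constant term of $\phi$ at $1$, which is at most $\|\phi\|$.

On side $\II$, consider first the part with $s\in\Sp_6(\mO)$.
There $\mathsf w=O(q^{-1})$ unless $\langle\mathsf J,\bar v\rangle$ and the coordinate of $-\alpha_1$ are integral.
As $\phi$ is invariant under conjugation by $L(\mO)$, we may average this condition over all unimodular $\mathsf J$, and then argue as on side $\I$.
Next let $s$ have Cartan type $(\lambda_1,\lambda_2,\lambda_3)\ne0$, and put $|\lambda|=\sum\lambda_i$.
Then $\mathsf m(s)=q^{-2|\lambda|}$, and the double coset of $s$ has volume $O(q^{6\lambda_1+4\lambda_2+2\lambda_3})$.
The integral of $\phi(s\bar v)$ over $V^-$ is at most $\|\phi\|$ times Harish-Chandra's function of $\GL_6$ at $s$. By Macdonald's formula, the latter is at most $q^{-5\lambda_1-3\lambda_2-\lambda_3}$ times a fixed polynomial in $\lambda$.
The sum of $q^{-|\lambda|}$ times this polynomial over $\lambda\neq0$ is $O(q^{-1})$. This proves \eqref{right}.

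The part of \eqref{sq} with $n$ and $r$ integral is $\int_{G_\Sigma}h^2$. Put $\phi=h^\vee*h$. The remainder is at most
\[
\bigl(\mathcal A(\phi)-\phi(1)\bigr)+\mathcal A(\phi*\phi_0^\vee).
\]
Since $\|h\|=\chi_\mu(1)$, this is $O(q^{-1})$. For $h=1_K$ it equals $\mathcal A(\phi_0^\vee)=O(q^{-2})$, because $\phi_0(1)=0$.

It remains to bound $\int_{G_\Sigma}h^2$ for the shells not covered by Lemma~\ref{rank1}.
If $\mu=0$, then $\val\prod p_j\ge2$ on $K\cap G_\Sigma$. As $\prod p_j$ is square-free, this set has volume $O(q^{-2})$.
For general $\mu$, the function $h^2$ has mass $O(1)$, of which only $O(q^{-1})$ lies outside $K\varpi^\mu K$.
The reduction of $\varpi^{\langle\omega_j,\mu\rangle}p_j(k_1\varpi^\mu k_2)$ is a non-zero polynomial of bounded degree in $(k_1,k_2)$.
So all but a proportion $O(q^{-1})$ of $K\varpi^\mu K$ lies over the shell of $\varpi^\mu$.
\end{proof}

\section{Self-duality and proof of Theorem~\ref{FL}}\label{s:dual}
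\subsection{Families of orbital integrals}
Let $k$ be a finite field of characteristic greater than $p_0$, with a non-trivial character $\psi_k$. Let $u\in k[z]$ satisfy $u(0)\ne0$.
For a finite extension $k'/k$ and a closed point $v$ of $\mA^1_{k'}$ with $u(v)\ne0$, we give the local field at $v$ the character $f\mapsto\psi_k(\tr\Res_vfu\,dz)$.
Below, $\Res$ always includes the form $u\,dz$.

Fix $\mu$ and integers $n,n_0,c\ge0$.
For a $k$-algebra $\sR$ and a monic $\Delta\in\sR[z]$ of degree $n$ prime to $u$, put $D=z\Delta$, and let $\mO_\sR$ be the $D$-adic completion of $\sR[z]$.
Let $\cB_\infty(\sR)$ consist of the pairs of such a $\Delta$ and a point $b=(x,e',w)\in Y(\mO_\sR[1/D])$ with
\[
z^{n_0}x_i\in\mO_\sR,\qquad\prod_{i=1}^8z^{n_0}x_i\in\Delta\,\mO_\sR^\times,\qquad D^c(e',w)\in\mO_\sR^6 .
\]
Reducing the fourteen coordinates $(z^{n_0}x,e',w)$ modulo $D^l$, with $l\ge2$, gives a scheme $\cB_l$ of finite type, and $\cB_\infty\simeq\cB_l\times\mA^\infty$.
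In this section $J_\bullet$ is taken relative to these coordinates. This changes neither \eqref{ft} nor the integrals in Proposition~\ref{mean}.

\begin{proposition}\label{dual}
We can choose $n_0$ depending only on $\mu$, with $n_0=0$ if $\mu=0$, and then $c=l$, so that the following holds for both sides.
There is a class $\mathcal K_\psi^\bullet$ in the Grothendieck group of mixed complexes on $\cB_l$ whose trace at a $k'$-point is
\[
|k'|^{-7l(n+1)}\prod_{v\mid D}O_v^{\bullet,\natural}(b),
\]
where the spherical function is $h_\mu$ at $z=0$ and the unit elsewhere.
Its Verdier dual is $\mathcal K^\bullet_{\psi^{-1}}$.
Moreover, the product vanishes if $z^{n_0}x$ or $D^c(e',w)$ is not integral.
\end{proposition}

\begin{proof}
\emph{Step 1: a proper family.}
On side $\I$ put $X_1=U\backslash G$, $X_2=U^-\backslash G$ and $G'=1$.
On side $\II$ put $X_1=N\backslash G$, $X_2=(V^-\backslash G)\times W_\II$ and $G'=\Sp_6$, acting by $(g,y)s=(s^{-1}g,ys)$.
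Let $\bar X_i=\mathrm{Spec}\,k[X_i]$ be the affine closure.
The form $\ell$ defines an equivariant $\mG_a$-torsor $X_i^\sharp\to X_i$.

The map $(g_1,g_2,y)\mapsto(g_1g_2^{-1},y)$ identifies $(X_1\times X_2)/(G\times G')$ with $N_\bullet\backslash(G\times W_\bullet)/R_\bullet$.
By Section~\ref{ss:base} we have maps $\sigma_i:Y\to X_i^\sharp$ which identify $Y\times G\times G'$ with the locus $x_1\cdots x_8\ne0$ in $X_1\times X_2$.
This locus is affine, so it is also the locus $x_1\cdots x_8\ne0$ in $\bar X_1\times\bar X_2$.

Let $\bar\cM_\infty$ classify a point of $\cB_\infty$ together with a point $(g_1,g_2,s)$ of the Beilinson--Drinfeld Grassmannian of $G\times G\times G'$ along $D$, such that
\[
\xi_1=\sigma_1(b)g_1\in\bar X_1(\mO_\sR),\qquad\xi_2=\sigma_2(b)g_2s\in\bar X_2(\mO_\sR),
\]
and such that $\gamma=g_1^{-1}g_2$ is a modification at $z=0$ of type at most $\mu$.
Let $\cM_\infty$ be the open part where $\xi_i\in X_i(\mO_\sR)$.
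On it, $\sigma_1(b)g_1$ and $\sigma_2(b)g_2s$ differ from integral points of the torsors by elements $c_1,c_2\in\mO_\sR[1/D]$. We put $\mathsf f=\Res(c_1+c_2)$.
With the appropriate sign for the $\mG_a$-actions, the sum of $h_\mu(\gamma)\psi_k(\tr\mathsf f)$ over a fiber of $\cM_\infty(k')\to\cB_\infty(k')$ is $\prod_vO_v^\bullet(b)$.

The $x_i$ are regular functions of $(\xi_1\gamma,\xi_2)$, and this determines a suitable $n_0$.
After multiplication by a power of $x_1\cdots x_8$, the coordinates $e',w$ and the entries of $g_2^{\pm1},s^{\pm1}$ are regular functions as well.
So their poles are bounded, and we take $c$ beyond this bound.
The conditions defining $\bar\cM_\infty$ therefore involve only a finite jet of $b$.
For large $l$ everything descends to a projective $\cB_l$-scheme $\bar\cM$, an open subscheme $\jmath:\cM\to\bar\cM$ and a function $\mathsf f$ on $\cM$.
Increasing $c$ to $l$ merely embeds $\cB_l$ as a closed subscheme of a larger one.

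\emph{Step 2: deformations.}
Fix a geometric point of $\bar\cM_\infty$ and representatives of $g_1,g_2,s$.
Over an infinitesimal or adic thickening $\sR$ of this point, $\mO_\sR$ is a product of rings $\sR[[z-v]]$ which does not depend on $\Delta$. Also $\Delta$ is recovered from $x$ by Weierstrass preparation.
Hence
\begin{equation}\label{def}
\text{deformations of }(\Delta,b,g_1,g_2,s)\text{ are the same as deformations of }(\xi_1,\xi_2,\gamma),
\end{equation}
and the three entries on the right vary independently.
Since the $X_i$ are smooth, $\gamma$ gives a smooth map from a space of frames over $\cM$ to the Schubert variety $\overline{\mathrm{Gr}}{}^\mu$.

We compute the dimension over the open orbit $\mathrm{Gr}^\mu$.
There the tangent space of $\cM_\infty$ is the quotient of $\xi_1^*TX_1\oplus\xi_2^*TX_2$ by a sublattice of colength $\dim\mathrm{Gr}^\mu$ in $\mathrm{Lie}(G\times G')(\mO)$.
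The invariant volume forms generate the determinants of the $\xi_i^*TX_i$.
By the definition of $J_\bullet$, the quotient has index $\sum_v\val_vJ_\bullet+\dim\mathrm{Gr}^\mu$ relative to the coordinate lattice $\mO^{14}$, torsion included. Thus
\begin{equation}\label{dim}
\dim\cM=14\,l(n+1)+\textstyle\sum_v\val_vJ_\bullet+\dim\mathrm{Gr}^\mu .
\end{equation}

Let $\mathcal F$ be the intersection complex of $\cM$, normalized to have weight zero. Up to shift and twist it is the pull-back of that of $\overline{\mathrm{Gr}}{}^\mu$.
Let $\mathcal K_\psi^\bullet$ be the direct image with compact support of $\mathcal F\otimes\mathcal L_\psi(\mathsf f)$, taken with the sign $(-1)^{\dim}$ on each component.
By \eqref{dim} it has the required traces. The duality will follow once we prove that
\begin{equation}\label{clean}
R\jmath_*(\mathcal F\otimes\mathcal L_\psi(\mathsf f))\ \text{ vanishes on }\ \bar\cM\setminus\cM .
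\end{equation}

\emph{Step 3: stabilizers at the boundary.}
Let $\mathsf y$ be a geometric point of $\bar\cM\setminus\cM$.
Say that $\xi_1\notin X_1(\mO_v)$ at a point $v$; the case of $\xi_2$ is treated in the same way.
Write $X_1=U_*\backslash G$, let $M_*$ be the Levi subgroup, and write $\xi_1=U_*mk_0$ with $m\in M_*(F_v)$ and $k_0\in G(\mO_v)$.

Let $\lambda\in X^*(M_*)$ be strictly dominant.
The map $g\mapsto g^{-1}v_\lambda$ is regular on $\bar X_1$, so $\val\lambda(m)\le0$.
If equality held, one of its coordinates would be a unit at $\xi_1$.
The non-vanishing locus of that coordinate in $X_1$ is affine, so it equals its non-vanishing locus in $\bar X_1$. This would give $\xi_1\in X_1(\mO_v)$.
Hence $\val\lambda(m)<0$.

Modulo $\nu$, which is a unit at $m$, the weight $\lambda$ is a positive combination of the weights of the relative invariants of Section~\ref{ss:char}.
So one of these invariants has a pole at $\ell\circ\mathrm{Ad}(m)$, and this form is not integral.
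Conjugating a suitable root subgroup by $k_0$, we find a homomorphism $\tau\mapsto\beta_\tau$ from $\mG_a$ to $G(\mO_v)$ with two properties. It fixes $\xi_1$, and it translates the fiber of $X_1^\sharp(F_v)$ above $\xi_1$ by $\tau c_0$, where $\Res c_0=1$.
We put $\beta_\tau=1$ at the other points of $D$.

\emph{Step 4: proof of \eqref{clean}.}
Consider the scheme which classifies a point of $\bar\cM$, a lift of $b$ modulo $D^{l'}$, and representatives of $g_1,g_2,s$ modulo the congruence subgroups of level $D^{l'}$.
It is smooth over $\bar\cM$. Let $(\sR_0,\mathfrak m)$ be its complete local ring at a point above $\mathsf y$, and lift the universal point to a triple $(\xi_1,\xi_2,\gamma)$ over $\sR_0$.
Let $\sR$ be the $\mathfrak m$-adic completion of $\sR_0[\tau]$.
By \eqref{def}, the triples $(\xi_1,\xi_2,\gamma)$ and $(\xi_1\beta_\tau,\xi_2,\gamma)$ define morphisms
\[
\mathsf p,\ \mathsf p':\mathrm{Spec}\,\sR\longrightarrow\bar\cM .
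\]
Both send the line $\mathrm{Spec}\,\bar k[\tau]$ to $\mathsf y$.

We show that they are regular morphisms if $l'$ is large.
Every first order deformation of the triple is attained by $\sR_0$ modulo a high power of $D$.
So both maps are surjective on tangent spaces at every closed point.
The complete local ring at such a point has the form $\hat\mO_{\mathsf y}[[T_1,\dots,T_d]]$.
The map from $\hat\mO_{\mathsf y}$ to it therefore extends to an endomorphism of $\hat\mO_{\mathsf y}[[T_1,\dots,T_d]]$ which is bijective on the cotangent space.
This endomorphism is surjective, and hence bijective because the ring is noetherian. (This is the argument of Gabber's cancellation theorem, see \cite{BS}.)
Regularity follows. By Popescu's theorem and smooth base change, $R\jmath_*$ commutes with $\mathsf p^*$ and with $\mathsf p'^*$.

The open set $X_1\subset\bar X_1$ is $G$-stable and $\gamma$ is unchanged. So $\cM$ has the same inverse image under the two maps, and so does $\mathcal F$.
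Let $(D',b',g_1',g_2',s')$ be the data attached to $\mathsf p'$. Then $\mathsf p'^*\mathsf f-\mathsf p^*\mathsf f$ is the residue along $DD'$ of
\[
\bigl(\sigma_1(b')g_1'-\sigma_1(b)g_1\beta_\tau\bigr)+\bigl(\sigma_2(b')g_2's'-\sigma_2(b)g_2s\bigr),
\]
where each difference is taken in a fiber of the torsor.
This expression lies in $\mO_\sR[1/DD']$. Its residue is thus an element of $\sR$, and it is congruent to $-\tau$ modulo $\mathfrak m$.
Restricting to the line, we find that the constant complex given by the stalk of \eqref{clean} at $\mathsf y$ is isomorphic to its twist by $\mathcal L_\psi(-\tau)$.
The stalk is therefore zero.
\end{proof}

\subsection{A vanishing criterion}
\begin{lemma}\label{van}
Let $\mathcal K$ be a class of mixed complexes on a scheme of finite type over $k$.
Suppose that the sum of $|\tr|^2$ over the $k'$-points tends to $0$ as $[k':k]\to\infty$, both for $\mathcal K$ and for its Verdier dual. Then $\mathcal K=0$.
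\end{lemma}
\begin{proof}
Suppose not. Write $\mathcal K=\sum n_i\mathcal F_i$ with distinct simple perverse sheaves $\mathcal F_i$ and $n_i\neq0$.
Replacing $\mathcal K$ by its dual, we may assume that the largest weight $\mathsf w$ is non-negative.
We use the orthogonality relations for trace functions of pure perverse sheaves (see \cite[Chapter~1]{Ka}).
They show that the Ces\`aro mean over $[k':k]$ of $|k'|^{-\mathsf w}\sum|\tr|^2$ tends to $\sum n_i^2$, taken over the $\mathcal F_i$ of weight $\mathsf w$.
This is positive, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{FL}}
First let $F=k((z))$.
Both sides are locally constant, so it suffices to compare them on $Y(F)$.
They vanish unless $z^{n_0}x$ is integral. We then call $\val\prod_iz^{n_0}x_i$ the \emph{index} of the point.
At a given point only a finite jet of $\psi$ matters, so we may assume that $\psi$ comes from a polynomial $u$.

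Fix $\mu$. If $\mu\ne0$, assume that the case of the unit is known.
Suppose that the identity fails for $h_\mu$. Let $n$ be the least index at which it fails, for any finite field of the given characteristic and any $\psi$. Fix such $k$ and $u$.
Let $\mathcal K_\psi$ be $\mathcal K_\psi^\I$ minus the normalized Fourier--Deligne transform of $\mathcal K_\psi^\II$ in the variable $w\in(D^{-l}\mO/D^l\mO)^3$.
Its dual is $\mathcal K_{\psi^{-1}}$. By \eqref{ft} its trace is
\[
|k'|^{-7l(n+1)}\Bigl(\prod_{v\mid D}O_v^{\I,\natural}(b)-\prod_{v\mid D}\Omega_v^\natural(b)\Bigr).
\]
So for fixed $\Delta$, the sum of $|\tr|^2$ is the squared $L^2$-norm of the expression in parentheses.

Suppose that $\mu=0$. Then $n>0$ by Lemma~\ref{rank1}, and by minimality the trace vanishes unless $\Delta=(z-v)^n$ with $v\in k'$.
Points of index $n$ lie in finitely many shells. By Proposition~\ref{mean}, each $v$ therefore contributes $O(|k'|^{-2})$, and the total is $O(|k'|^{-1})$.

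Suppose that $\mu\ne0$. Then the trace vanishes unless $\Delta=z^n$, and Proposition~\ref{mean} again gives $O(|k'|^{-1})$.

In both cases Lemma~\ref{van} shows that $\mathcal K_\psi=0$. Taking $k$-points with $\Delta=z^n$, we contradict the choice of $n$.

Finally, for $h=1_{K\varpi^\mu K}$ both sides are constructible motivic exponential functions of $(m,\mu)$ and the uniformizer.
The transfer principle of Cluckers and Loeser \cite{CL} gives the theorem in characteristic zero, after increasing $p_0$ independently of $\mu$. \qed

\section{Rapid decay of theta series}\label{s:decay}
The periods we use are not over compact sets. We remove their growth by a Hecke operator, in the spirit of \cite{LV,BLZZ}, but at a single finite place.
The analysis of orbits follows the method of Knop \cite{Kn} and Sakellaridis \cite{Sa}.
In this section we work in $\bar G$ and omit the bars. Let
\[
R=HU^-\quad\text{or}\quad R=QV^-,\qquad X=R\backslash G,
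\]
and extend $\ell$ to a homomorphism $R\to\mG_a$. We regard the weights of $\rho$ as cocharacters of $T$.
One of them is $t\mapsto(\mathrm{diag}(t,1,t,1,t,1),t,1)$.

\subsection{Borel orbits}
\begin{lemma}\label{color}
$R$ has an open orbit on $G/B$, with trivial stabilizer.
For each simple root $\alpha$, the connected generic stabilizer of $R$ on $G/P_\alpha$ is either the image of a conjugate of a weight of $\rho$, or a group $\mG_a$ on which $\ell\ne0$.
\end{lemma}
\begin{proof}
Once the first assertion is known, the stabilizers in the second have dimension one. It then suffices to exhibit a subgroup of the required kind.
If $\alpha$ is not a root of $M$ (resp.\ $L$), we take a generic conjugate of the root group of $-\alpha$ under this Levi subgroup.

For $R=HU^-$, the group $\mathrm{PGL}_2$ acts simply transitively on triples of distinct lines, and the stabilizer of two lines is the required torus.

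For $R=QV^-$ we must study $\GSp_6$ acting on pairs of a flag and a Lagrangian.
The standard flag is generic. Its stabilizer is generated by $N_M$ and the elements $\mathrm{diag}(u_i,\lambda/u_i)_i$.
Lagrangians transversal to $\langle e_1,e_3,e_5\rangle$ correspond to symmetric matrices $(z_{ij})$.
The group $N_M$ translates the diagonal entries, and the torus multiplies $z_{ij}$ by $u_iu_j/\lambda$.
So $z_{12}z_{13}z_{23}\ne0$ is a free orbit modulo the center.

For $\alpha=\alpha_6$, the group $\GSp_6\cap P_\alpha$ contains the translations of $z_{12}$.
For $\alpha=\alpha_2$, it contains the third $\SL_2$, which sends $z_{12}$ to $z_{12}-cz_{13}z_{23}/(1+cz_{33})$.
In both cases its open orbit contains a matrix whose only non-zero entries are $z_{13}$ and $z_{23}$.
That matrix is fixed by $(u_1,u_2,u_3,\lambda)=(1,1,t,t)$. The other roots of $L$ are similar.
\end{proof}

For $x\in X$, let $B_x$ and $N_x$ be the stabilizers. They are conjugate to subgroups of $R$, so $\ell$ is defined on them. Consider the character of $B_x$ given by
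\[
\eta_x=\det\bigl(T_xX/T_x(xB)\bigr)\cdot\det(\mathrm{Lie}\,N_x).
\]

\begin{lemma}\label{chain}
Suppose that $x$ is not in the open $B$-orbit and that $\ell(N_x)=0$.
Then $\eta_x$ is non-trivial on $B_x^\circ$, and the image of $B_x$ in $T$ contains the image of a weight of $\rho$.
\end{lemma}
\begin{proof}
We argue by induction on the codimension of $xB$.
Choose a simple root $\alpha$ with $\dim xP_\alpha>\dim xB$, and let $x'$ lie in the open $B$-orbit of $xP_\alpha$.
Let $C$ be the stabilizer of $x$ in $P_\alpha$, and let $U_\alpha$ be the unipotent radical of $P_\alpha$.
Then $C^\circ\subset B$, and $C$ has an open orbit on $P_\alpha/B$.
So the image of $C^\circ$ in $\mathrm{PGL}_2$ either (a) is a torus, or (b) contains the unipotent radical of the Borel subgroup.

We identify $B_{x'}$ with $C\cap B'$ for a generic Borel subgroup $B'\subset P_\alpha$. Then $N_{x'}=C\cap U_\alpha\subset N_x$.
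Put $\eta=\det(T_xX/T_x(xP_\alpha))\det(\mathrm{Lie}(C\cap U_\alpha))$, a character of $C$.
On identity components we have $\eta_{x'}=\eta$, while $\eta_x=\eta\alpha^{-1}$ in case (a) and $\eta_x=\eta$ in case (b).
In case (a), $\alpha$ is trivial on $(C\cap B')^\circ$.
Hence in both cases $\eta_x=\eta_{x'}$ on $(C\cap B')^\circ\subset B_x$. The two images of this group in $T$ agree up to the reflection $s_\alpha$.
If $x'$ is not in the open orbit, we conclude by induction.

If $x'$ is in the open orbit, then $C^\circ$ is described by Lemma~\ref{color}. Case (b) is excluded because $\ell(N_x)=0$.
So $C^\circ$ is the required torus, $\eta=1$ and $\eta_x=\alpha^{-1}$.
\end{proof}

Let $v$ be a place. Let $\mathcal S_s$ be the normalized compact induction to $G(F_v)$ of the character $\psi\circ\ell$ of $R(F_v)$.
For $R=QV^-$ we twist it by $\delta_Q^{s/4}$; for $R=HU^-$ there is no parameter $s$.

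\begin{corollary}\label{local}
\begin{enumerate}
\item Let $v$ be finite. There is a spherical Hecke operator $\zeta_s$, entire in $s$, such that $\zeta_0$ is non-zero on every tempered unramified representation, with the following property.
Let $M'U'$ be a standard parabolic subgroup, and let $X'\subset X$ be closed, $M'U'$-stable and disjoint from the open $B$-orbit.
Then for spherical $\xi\in\mathcal S_s$, the image of $\zeta_s\xi$ in the $U'$-coinvariants of $\mathcal S_s|_{X'}$ is zero.
\item Let $\pi_v$ be a unitary principal series. If $v$ is archimedean, assume that it is real and that no weight of $\rho$ vanishes on the infinitesimal character.
Then an $R$-equivariant functional on $\pi_v$ (with $s=0$) is determined by its restriction to the open orbit. The space of these functionals has dimension one.
\end{enumerate}
\end{corollary}
\begin{proof}
There are finitely many $B(F_v)$-orbits on $X(F_v)$.
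The normalized $N$-coinvariants of the sections of $\mathcal S_0$ over the orbit of $x$ vanish if $\ell(N_x)\ne0$.
Otherwise, integration over $N_x\backslash N$ shows that they are induced from the image of $B_x(F_v)$ in $T$, with a character of absolute value $|\eta_x|^{-1/2}$.
By Lemma~\ref{chain}, for each non-open orbit some $t_x\in T(F_v)$ therefore acts on them by a scalar $c_x(s)$ with $|c_x(0)|\ne1$.

Let $\zeta_s$ have Satake transform $\prod_x\prod_{w}(wt_x-c_x(s))$, with $w$ running over the Weyl group.
It kills the unramified part of the $N$-coinvariants of $\mathcal S_s|_{X'}$.
The Jacquet functor is faithful on the Iwahori block of $M'$, and (1) follows.

The same computation shows that for finite $v$ the non-open orbits support no functional.
For real $v$, Bruhat's theory adds symmetric powers of the normal space, and these contribute real characters only.
The inducing character of $\pi_v$ is not real on the cocharacter given by Lemma~\ref{chain}, so the conclusion is the same.
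The open orbit is a single free orbit, so the dimension is at most one.
A non-zero functional exists by meromorphic continuation of the integral over the open orbit \cite{GSS}.
\end{proof}

\subsection{Theta series}
Let $F$ be a number field. For $f\in C_c^\infty(G(\mA))$ let $K_f(x,y)=\sum_\gamma f(x^{-1}\gamma y)$.
Let $E(g,\mathsf f_s)$ be the Eisenstein series on $\mathrm{PGSp}_6$ attached to a smooth holomorphic section of $I(s)=\mathrm{Ind}_Q\delta_Q^{s/4}$.
It converges for $\mathrm{Re}\,s>2$ and is holomorphic at $s=0$; see \cite{La} for smooth sections. Put
\[
\Theta_f(x)=\int_{[HU^-]}K_f(x,r)\psi(r)\,dr,\qquad
\Theta_{f,\mathsf f_s}(x)=\int_{[\mathrm{PGSp}_6]}\int_{[V^-]}K_f(x,\bar vg)\psi(\bar v)E(g,\mathsf f_s)\,d\bar v\,dg .
\]
These functions have uniform moderate growth.

\begin{proposition}\label{decay}
Let $v$ be a finite place. There is a spherical Hecke operator $\zeta$ at $v$, non-zero on all tempered unramified representations, such that $\zeta\Theta_f$ and $\zeta\Theta_{f,\mathsf f_0}$ are rapidly decreasing whenever the data are spherical at $v$.
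\end{proposition}
\begin{proof}
Let $\Theta$ be $\Theta_f$, or $\Theta_{f,\mathsf f_s}$ with $\mathrm{Re}\,s\ge3$. Unfolding gives $\Theta(g)=\sum_{\gamma\in X(F)}\xi(\gamma g)$, with $\xi$ in the adelic analogue of $\mathcal S_s$.

The complement of the open $R\times B$-orbit in $G$ is the zero set of a function $g\mapsto\langle v^*,gv_\lambda\rangle$. Here $\lambda\ne0$ is dominant and $v^*$ is an $R$-eigenvector.
Let $g$ lie in a Siegel set, with toral part $a$, and put $\|a\|=\max_\alpha a^\alpha$.
Let $M'U'$ be the standard parabolic subgroup whose Levi subgroup has the simple roots with $a^\alpha\le\|a\|^\delta$.
The weight $\lambda$ is a positive combination of all the simple roots.
So for small $\delta$ there is $\varepsilon>0$ with $a^{\lambda'}\gg\|a\|^\varepsilon$ for every weight $\lambda'$ of $V_\lambda^{U'}$.
By \cite[I.2.10]{MW}, $\zeta_s\Theta(g)$ differs from its constant term along $U'$ by a rapidly decreasing quantity.

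Let $X'$ be the set of $x$ such that $v^*x$ vanishes on $V_\lambda^{U'}$.
The contribution to the constant term of each $U'(F)$-orbit in $X'(F)$ vanishes by Corollary~\ref{local}(1).
For $\gamma\notin X'(F)$, the form $v^*\gamma$ takes a non-zero rational value on a weight vector in $V_\lambda^{U'}$. By the product formula,
\begin{equation}\label{height}
\|v^*\gamma ug\|\gg\|a\|^\varepsilon
\end{equation}
for $u$ in a compact fundamental domain of $[U']$.

If $R=HU^-$, then $v^*$ is $R$-invariant. So $\|v^*x\|$ is bounded on the support of $\zeta_s\xi$, and no $\gamma$ contributes for large $\|a\|$.

If $R=QV^-$, then either $v^*$ is invariant, or on this support $\|v^*x\|$ is comparable to a positive power of the height on $Q\backslash\mathrm{PGSp}_6$.
Comparing with the series at $s=3$, we get from \eqref{height}
\[
\zeta_s\Theta_{f,\mathsf f_s}(g)\ll\|a\|^{C-\varepsilon'\sigma}\qquad(\mathrm{Re}\,s=\sigma\ge3),
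\]
locally uniformly in $s$, with $C$ and $\varepsilon'>0$ independent of $\sigma$.
By the functional equation of $E$, the function $\zeta_s\zeta_{-s}\Theta_{f,\mathsf f_s}$ satisfies this bound on both lines $\mathrm{Re}\,s=\pm\sigma$.

Consider the rectangle $|\mathrm{Re}\,s|\le\sigma$, $|\mathrm{Im}\,s|\le\mathsf T$. Clear the poles in it by a polynomial which is non-zero at $0$.
On the horizontal sides the function is $O(\|a\|^{C(\sigma)})$.
The exponent does not depend on $\mathsf T$, since it is governed by the real parts of the exponents of $E$ \cite[I.4.1]{MW}.
As $\mathsf T\to\infty$, the harmonic measure of these sides at $0$ tends to zero.
By subharmonicity, the value at $s=0$ is $O(\|a\|^{C+1-\varepsilon'\sigma})$ for every $\sigma$.
We take for $\zeta$ the product of the operators found in the two cases.
\end{proof}

\section{Comparison of the relative trace formulas}\label{s:comp}
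Let $F$ be a number field. Let $S$ be a finite set containing the archimedean places, those above the primes up to $p_0$, and those where $\psi$ is ramified.
Functions on $G(\mA)$ act on automorphic forms on $\bar G$ after integration over $Z(\mA)$.

\subsection{Ginzburg's integral and the Siegel--Weil formula}\label{ss:gin}
For a cusp form $\varphi$ put
\[
\cP^-(\varphi)=\int_{[\bar HU^-]}\varphi(r)\psi(r)\,dr,\qquad
\cZ(\varphi,\mathsf f_s)=\int_{[\mathrm{PGSp}_6]}\int_{[V^-]}\varphi(\bar vg)\psi(\bar v)E(g,\mathsf f_s)\,d\bar v\,dg .
\]
Up to translation by an element of $G(F)$, the second is the integral of \cite{Gi}.

\begin{theorem}[Ginzburg \cite{Gi}]\label{gin}
Let $\varphi$ lie in an irreducible cuspidal representation $\pi$, with all data unramified outside $S$. Then
\[
\cZ(\varphi,\mathsf f_s)=Z_S(W_\varphi,\mathsf f_s)\,\frac{L^S(s+\frac12,\pi,\rho)}{\zeta_F^S(s+2)\,\zeta_F^S(2s+2)} .
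\]
Here $Z_S$ is a local integral which depends only on the restrictions to $F_S$-points of the Whittaker function $W_\varphi$ and of $\mathsf f_s$.
It is meromorphic in $s$, and for generic $\pi$ it can be made non-zero at any given point.
\end{theorem}

We let $L_S(s+\frac12,\pi_S)$ be one of the integrals $Z_S$ for $\pi_S^\vee$ whose order of pole at $s=0$ is maximal.
It has no zero at $s=0$. If $\pi$ is globally generic, then $\Lambda(s,\pi)$ is holomorphic at $\frac12$ because $E$ is holomorphic at $0$.

Let $\Gamma=(H\times H)/Z=\mathrm{GSO}(\Mat_2)$. It acts on $G$ and on $\Mat_2^3$ by $x\cdot h=h_1^{-1}xh_2$.
Let $\lambda=\det h_2/\det h_1$ and $g_\lambda=t(1\cdot h)\in T_1\cap\GSp_6$. For $s\in\Sp_6(\mA)$ put
\[
\theta(g_\lambda s,h;\Phi)=|\lambda|^3\sum_{x\in\Mat_2(F)^3}(\omega(s)\Phi)(x\cdot h),\qquad\mathsf f_\Phi(g_\lambda s)=|\lambda|^3(\omega(s)\Phi)(0).
\]
Then $\mathsf f_\Phi\in I(0)$. We use the regularized Siegel--Weil formula \cite{KR,I1}, in its form for similitudes \cite{I2}.
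Let $v'\notin S$ and $\Phi_{v'}=\Phi_0$. There is a spherical function $\mathsf r$ on $\mathrm{SO}(\Mat_2)(F_{v'})$, of integral $1$, such that $\theta(g,h;\omega(\mathsf r)\Phi)$ is rapidly decreasing on $[\mathrm{SO}(\Mat_2)]$ and
\begin{equation}\label{sw}
\int_{[\mathrm{SO}(\Mat_2)]}\theta(g,h'h;\omega(\mathsf r)\Phi)\,dh'=c\,E(g,\mathsf f_\Phi).
\end{equation}
The constant $c>0$ depends only on the measures.

\subsection{The identity of relative characters}
Let $f'\in C_c^\infty(G_\I^\circ(F_S))$. Let $(f_k,\Phi_k)$ be a finite family with $f_k\in C_c^\infty(G_\II^\circ(F_S))$ and $\Phi_k$ a Schwartz function on $\Mat_2(F_S)^3$.
We say that they \emph{match} if $O_{f'}=\sum_k\Omega_{f_k,\Phi_k}$.
We extend these data by $1_K$ and $\Phi_0$ outside $S$.
For a character $\mathfrak c$ of the spherical Hecke algebra $\mathcal H^S$ of $\bar G$, let $L^2_{\mathfrak c}\subset L^2([\bar G])$ be its eigenspace.

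\begin{theorem}\label{spec}
Suppose that $\mathfrak c$ is tempered at some place $v\notin S$. Then $L^2_{\mathfrak c}$ is cuspidal, and for matching data we have
\[
\sum_\varphi\cP(f'\varphi)\,\cP^-(\bar\varphi)=c'\sum_k\sum_\varphi\cW(f_k\varphi)\,\cZ(\bar\varphi,\mathsf f_{\Phi_k}).
\]
Here $\varphi$ runs over an orthonormal basis of $L^2_{\mathfrak c}$ consisting of automorphic forms, and $c'>0$ depends only on the measures.
\end{theorem}
\begin{proof}
We omit the sum over $k$. Let $\zeta$ be the operator of Proposition~\ref{decay} at $v$.
For $\phi\in\mathcal H^S$, extend both $f'$ and $f$ by a lift of $\zeta^2\phi$ outside $S$.
By Theorem~\ref{FL}, $O_{f'}=\Omega_{f,\Phi}$ on $M(\mA)$.

Let $k_f$ denote the kernel on $G$, and put
\[
\Psi(g)=\int_{[N]}\int_{[V^-]}k_f(n,\bar vg)\,\psi(n)^{-1}\psi(\bar v)\,d\bar v\,dn .
\]
By reduction theory, $\Psi$ has compact support on $[\GSp_6]$.
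Only the open cells contribute to the kernels. Unfolding by Lemma~\ref{cell}, we get for $h\in\Gamma(\mA)$
\begin{align*}
\int_{[U]}\int_{[U^-]}k_{f'}(uh_1,\bar uh_2)\,\psi(u)^{-1}\psi(\bar u)\,d\bar u\,du&=\sum_{m\in M(F)}O_{f'}(m\cdot h),\\
\int_{\Sp_6(F)\backslash g_\lambda\Sp_6(\mA)}\Psi(g)\,\theta(g,h;\Phi)\,dg&=\sum_{m\in M(F)}\Omega_{f,\Phi}(m\cdot h).
\end{align*}
In the second line the kernel gives a sum over $t\in T_1(F)$. The integral over $[N_M]$ then selects the terms of $\theta$ with $\det x_i=t_i$, and $t(m\cdot h)=t(m)g_\lambda$.
The two left-hand sides are therefore equal.

Convolve in $h$ with $\mathsf r$, at a place $v'\ne v$. The second expression becomes integrable over $[\Gamma]$, and we evaluate its integral by \eqref{sw}.
In the first expression, $f'$ is replaced by an average of its translates under $\Gamma(F_{v'})$.
Integrating over $h_2$ first, we obtain $\cP$ of the corresponding theta series. This converges by Proposition~\ref{decay}, and it is unaffected by the translations. Thus
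\begin{equation}\label{rtf}
\cP(\Theta_{f'})=c'\,\cW(\Theta_{f,\mathsf f_\Phi}).
\end{equation}

By the Dixmier--Malliavin theorem, the test functions at $S$ are finite sums of convolutions. Give one factor $\zeta$ to each factor of these convolutions.
The pair $(\bar HU,\psi_U^{-1})$ is conjugate to $(\bar HU^-,\psi_{U^-})$ under $G(F)$.
So by Proposition~\ref{decay}, each side of \eqref{rtf} is a finite sum of terms $\langle\phi\,\theta_1,\theta_2\rangle$, with $\theta_1,\theta_2\in L^2([\bar G])$ independent of $\phi$.
By the spectral theorem, each side is the integral of $\hat\phi$ against a finite measure on the spectrum of $\mathcal H^S$.
The two measures agree by the Stone--Weierstrass theorem, and so do their masses at $\mathfrak c$.

These masses are obtained by projecting to $L^2_{\mathfrak c}$.
The continuous spectrum contains no Hecke eigenvector, and a residual representation is not tempered at $v$ \cite[Proposition~4.10]{Cl}. So $L^2_{\mathfrak c}$ is cuspidal.
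Dividing by $\mathfrak c(\zeta)^2\ne0$, we obtain the theorem.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}
Let $F=\mQ$, let $\pi$ be as in the theorem, and let $\mathfrak c$ be its Hecke character.
For $v\in S$ write $\pi_v=\mathrm{Ind}_B\chi_v=\mathrm{Ind}_P\sigma_v$.
We isolate $\pi$ in Theorem~\ref{spec} by moving the test functions to infinity along $A$.

\subsection{The archimedean components}
\begin{lemma}\label{finite}
The representations $\pi'$ occurring in $L^2_{\mathfrak c}$ have finitely many archimedean components, and their infinitesimal characters are purely imaginary.
If $\pi'_\infty$ has the infinitesimal character of $\pi_\infty$, then $\pi_\infty'\simeq\pi_\infty$.
\end{lemma}
\begin{proof}
Regard $\pi'$ as a representation of the Levi subgroup of type $E_7$ in $E_8$.
The global intertwining operators satisfy $M(-s)M(s)=1$.
Hence the product over $v\in S$ of the Plancherel factors $\mu_v(s,\pi'_v)$ depends only on $\mathfrak c$.
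At a prime $p$ the factor is rational in $p^{-s}$.

Embed $\pi'_\infty$ in $\mathrm{Ind}_B\chi'$, and write $\chi'\circ\omega=|\cdot|^{\lambda'_\omega}\mathrm{sgn}^{\epsilon'_\omega}$ for the weights $\omega$ of $\rho$.
Use the same letters without primes for $\chi_\infty$.
By reduction to rank one, up to a constant and a factor independent of $\pi'$,
\[
\mu_\infty(s,\pi'_\infty)=\prod_\omega(s+\lambda'_\omega)\tan\tfrac\pi2(s+\lambda'_\omega+\epsilon'_\omega).
\]
The divisor of $\mu_\infty(s,\pi'_\infty)/\mu_\infty(s,\pi_\infty)$ lies in a horizontal strip.
It is also a finite sum of vertically periodic divisors. So it is killed by a product of vertical difference operators, and it must be zero.
The divisor of the rational part is then finite and $2$-periodic, hence zero.
Thus the multisets $\{\lambda'_\omega\}$ and $\{\lambda_\omega\}$ agree.
The $\lambda_\omega$ are distinct and imaginary, so the tangent factors determine the sign attached to each of them.
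The lemma follows, because the weights of $\rho$ generate the cocharacters of $\bar T$.
\end{proof}

\subsection{Asymptotic functionals}
Let $\pi'$ occur in $L^2_{\mathfrak c}$ and let $v\in S$. Let $\mathcal L$ be a continuous functional on $\pi'_v$ which transforms under $U$ by a unitary character.
Write $\pi'_{v,U}$ for the normalized Jacquet module, taken Hausdorff if $v=\infty$.
For a vector $\varphi$, consider the function
\[
F_\varphi(a)=\delta_P^{-1/2}(a)\,\mathcal L(a\varphi),\qquad a\in A(\mQ_v),
\]
as the $\alpha_j(a)$, $j\in\mathcal I$, tend to $0$.

If $v$ is finite, the germ of $F_\varphi$ depends only on the image of $\varphi$ in $\pi'_{v,U}$. So it is the germ of a unique $A$-finite function.

If $v=\infty$, restrict to a ray $a_t$ with $\alpha_j(a_t)=e^{-t}$.
For $Y\in\mathrm{Lie}\,U$, the function $F_{Y\varphi}$ is a multiple of $e^{-t}F_\varphi$.
By Lemma~\ref{finite} and the Harish-Chandra homomorphism, there is a polynomial $\mathsf q$ with imaginary roots such that $\mathsf q(d/dt)F_\varphi=e^{-t}F_{\varphi'}$, where $\varphi'$ depends continuously on $\varphi$.
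Starting from an exponential bound and integrating repeatedly, we see that $F_\varphi$ is an exponential polynomial with imaginary exponents, up to $O(e^{-t/2})$.

In both cases let $\mathcal L_U(\varphi)$ be the value of the main term at $a=1$. This is a continuous functional on $\pi'_{v,U}$.

Let $\tau_v$ be the generalized $\mathfrak z$-eigenspace of $\pi_{v,U}$ belonging to $\sigma_v$.
Its constituents are all isomorphic to $\sigma_v$. It has a unique irreducible quotient, since $\mathrm{Hom}_M(\pi_{v,U},\sigma_v)=\mathrm{End}(\pi_v)$.

\begin{lemma}\label{left}
For $\mathcal L=\cP_v$ or $\cW_v$, the functional $\mathcal L_U$ is non-zero on $\tau_v$.
\end{lemma}
\begin{proof}
Realize $\pi_v$ as $\mathrm{Ind}_{P^-}\sigma_v$. On sections compactly supported in the open cell,
\[
\mathcal L(\varphi)=\int_U\mathcal L_0(\varphi(u))\,\psi(u)^{-1}\,du
\]
for a functional $\mathcal L_0$ on $\sigma_v$.
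It is non-zero, by Corollary~\ref{local}(2) for $\cP_v$ and by the analogous standard fact for $\cW_v$.
These sections map into $\tau_v$, and a change of variables gives $\mathcal L_U(\varphi)=\mathcal L_0(\int_U\varphi(u)\,du)$.
\end{proof}

\subsection{Test data}
Let $\mathcal D\subset\mathrm{ind}_{\SL_2^3}^M\omega$ consist of the sections over $\mQ_S$ whose restriction to $T_1$ lies in $C_c^\infty(T_1)\otimes C_c^\infty(\Mat_2^3)$.
It is dense and stable under $\mathfrak z_S=\otimes_{v\in S}\mathfrak z_v$.
Fix $\alpha\in C_c^\infty(U(\mQ_S))$ of integral $1$. For $\Xi\in\mathcal D$, choose data supported in the open cells such that
\begin{align*}
\int_{U^-}f'(um\bar u)\,\psi(\bar u)\,d\bar u&=\alpha(u)\,\Omega_\Xi(m),\\
\sum_k\int_{\Sp_6}\int_{V^-}f_k(ums\bar v)\,\psi(\bar v)\,\omega(s)\Phi_k\,d\bar v\,ds&=\alpha(u)\,\Xi(m).
\end{align*}
This is possible by Lemma~\ref{cell} and the Dixmier--Malliavin theorem.

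Translate $f'$ and the $f_k$ on the left by $a\in A(\mQ_S)$.
The two orbital integrals become $\delta_P(a)\hat\alpha_\bullet(a)\Omega_\Xi(a^{-1}m)$, where
\[
\hat\alpha_\I(a)=\int\alpha(u)\psi_U(aua^{-1})\,du,\qquad\hat\alpha_\II(a)=\int\alpha(u)\psi_N(aua^{-1})\,du .
\]
Decompose $L^2_{\mathfrak c}$ into irreducible pieces $\pi'$. Summing over an orthonormal basis of $\pi'$, put
\[
\varphi^\I_{\pi'}(\Xi)=\sum_\varphi\cP^-(\bar\varphi)\,f'\varphi,\qquad
\varphi^\II_{\pi'}(\Xi)=\sum_k\sum_\varphi\cZ(\bar\varphi,\mathsf f_{\Phi_k})\,f_k\varphi .
\]
Then Theorem~\ref{spec} reads
\[
\hat\alpha_\II(a)\sum_{\pi'}\cP\bigl(a\varphi_{\pi'}^\I(\Xi)\bigr)=c'\,\hat\alpha_\I(a)\sum_{\pi'}\cW\bigl(a\varphi_{\pi'}^\II(\Xi)\bigr).
\]
The level is bounded in terms of $\Xi$. By Lemma~\ref{finite}, the sums therefore run over a finite set independent of $a$.
For small $a_p$ and $a_\infty=a_t$ we have $\hat\alpha_\bullet(a)=1+O(e^{-t})$. Comparing main terms, we get
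\begin{equation}\label{germ}
\sum_{\pi'}\cP_U\bigl(\varphi_{\pi'}^\I(\Xi)\bigr)=c'\sum_{\pi'}\cW_U\bigl(\varphi_{\pi'}^\II(\Xi)\bigr).
\end{equation}

The image of $\varphi^\bullet_{\pi'}(\Xi)$ in the Jacquet module depends on $\alpha$ only through its integral.
So, up to one and the same modulus character, it depends $M$-equivariantly on $\Omega_\Xi$ for $\bullet=\I$ and on $\Xi$ for $\bullet=\II$.
By Section~\ref{ss:weil}, both images are $\mathfrak z_S$-equivariant in $\Xi$.

Choose an element of $\mathfrak z_S$ which acts on the finitely many Jacquet modules in \eqref{germ} as the projection to the generalized eigenspace of $\otimes\sigma_v$, and apply it to $\Xi$.
If $\pi'$ survives, then $\pi'_p$ has the cuspidal support of $\pi_p$ for $p\in S$, and $\pi'_\infty$ has the infinitesimal character of $\pi_\infty$.
Hence $\pi'\simeq\pi$, by Lemma~\ref{finite} and the irreducibility of the $\pi_p$.

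Now we factor the periods on $\iota_k(\pi)$.
The functional $\varphi\mapsto\cP^-(\bar\varphi)$ is the complex conjugate of a translate of $\cP$ by an element of $G(\mQ)$. So it is $\bar c_k$ times a fixed local functional.
By Theorem~\ref{gin}, $\varphi\mapsto\cZ(\bar\varphi,\cdot)$ is $\bar w_k\Lambda(\frac12,\pi)$ times a fixed non-zero local functional $Z_S^0$, the leading Laurent coefficient of $Z_S$ at $s=0$ up to a constant.
Therefore
\begin{equation}\label{final}
\|\cP\|_\pi^2\;C_\I(\Xi)=\Lambda(\tfrac12,\pi)\,\|\cW\|_\pi^2\;C_\II(\Xi)\qquad(\Xi\in\mathcal D),
\end{equation}
where the linear forms $C_\bullet$ depend only on $\pi_S$.
By Corollary~\ref{local}(2), each is a product over $v\in S$. The factor at $v$ is an equivariant map to $\tau_v$, followed by the functional of Lemma~\ref{left}.

\subsection{Non-vanishing and conclusion}
\begin{lemma}\label{nonzero}
$C_\I$ and $C_\II$ are non-zero.
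\end{lemma}
\begin{proof}
By Lemma~\ref{left}, it suffices to show that each map to $\tau_v$ has dense image.
Since $\tau_v$ has a unique irreducible quotient, it is enough that its composite with $\tau_v\to\sigma_v$ is non-zero.
In the model $\mathrm{Ind}_P\sigma_v$, this quotient map is evaluation at $1$.

View the local components of $\cP^-$ and $Z^0_S$ as generalized sections of $\mathrm{Ind}_P\sigma_v$.
By Corollary~\ref{local}(2), their restrictions to the open cells $G_\bullet^\circ$ are non-zero.
By equivariance, these restrictions are determined by their values at $1$.

On side $\I$ this value is a non-zero generalized vector of $\sigma_v$. The composite is its integral against $\Omega_\Xi$, up to a modulus character.
The $\Omega_\Xi$ are dense in $C_c^\infty(M)$, so the composite is non-zero.

On side $\II$ the value is a non-zero $\SL_2^3$-map from $I_v(0)$ to the generalized vectors of $\sigma_v$.
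The composite is obtained by applying it to the sections $\mathsf f_{\Xi(t)}$ and integrating over $T_1$.
So we need it to be non-zero on the sections $\mathsf f_\Phi$.
The space $I_v(0)$ is the sum of the spaces of Siegel--Weil sections attached to the quaternary quadratic spaces of trivial discriminant \cite[Section~2]{KR}.
Apart from $\Mat_2$ these spaces are anisotropic.
For an anisotropic space, the Weil representation of $\SL_2^3$ is a direct sum of square-integrable representations. It has no non-zero map to the generalized vectors of the unitary principal series $\sigma_v$.
The lemma follows.
\end{proof}

If $C_\II=\kappa\,C_\I$ for a constant $\kappa$, then $\kappa\ne0$ by Lemma~\ref{nonzero}, and \eqref{final} is the formula of Theorem~\ref{main}.
If the two forms are not proportional, then \eqref{final} forces both sides of the formula to vanish for every $\pi$, and we take $\kappa=1$.
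This proves Theorem~\ref{main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
If $L_S(s,\pi_S)$ is holomorphic at $\frac12$, this follows at once from the theorem.
Otherwise the holomorphy of $\Lambda$ gives $\|\cW\|_\pi^2L^S(\frac12,\pi,\rho)=0$, and likewise for $\pi'$. Then both sides vanish.
\end{proof}

\end{document}
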